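\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ass}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\D}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
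\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sA}{\mathsf A}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sH}{\mathsf H}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title[Large-amplitude modulation of convection patterns]{Large-amplitude modulation of convection patterns:\\ validity of the Cross--Newell equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Cross--Newell equations of phase diffusion and mean drift govern slow modulations of rolls and cellular patterns in three-dimensional Rayleigh--B\'enard convection. The patterns are assumed diffusively spectrally stable. They may be far from onset, and their wave vectors may vary by amounts of order one. The approximation holds to all orders on the diffusive time scale $\eps^{-2}$, where $\eps^{-1}$ is the aspect ratio, and it is stable under perturbations whose $H^1$ norm is below a threshold independent of $\eps$. Because the mean flow is nonlocal, one global spectral condition is also required. We show that this condition is necessary, apart from a marginal case, and that it is automatic for rolls of arbitrary orientation with wavenumbers in a short interval. As a corollary, spectrally stable patterns are nonlinearly stable in the infinite layer.
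\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

The rolls seen in a wide layer of fluid heated from below are rarely straight. Their direction and spacing change by amounts of order one over many wavelengths. The standard description of such patterns is the system of phase diffusion and mean drift equations of Cross and Newell \cite{CN}, derived formally from the Boussinesq equations at finite Rayleigh number by Newell, Passot and Souli \cite{NPS}. This paper proves that description for smooth modulations of stable patterns.

Our starting point is the work of M\'etivier and Zumbrun \cite{MZ}. They justified large-amplitude multidimensional modulations of reaction--diffusion waves, of length scale $\eps^{-1}$, for times of order $\eps^{-1}$. They left open the diffusive scaling, problems whose stability analysis does not reduce to one dimension, and systems with conservation laws. Convection has all three features. A modulated steady pattern evolves only over times of order $\eps^{-2}$, its stability depends on oblique disturbances, and conservation of mass couples the phase to a nonlocal mean flow.

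\medskip
{\bf Notation.} Points of the layer are $(x,z)$ with $x\in\R^2$ and $0<z<1$. A \emph{field} $V$ has four components, a velocity $v=(V_h,V_3)$ and a temperature $V_4$. We put $\dv V=\dv v$ and $B(V,V')=(v\cdot\nabla)V'$. Gradients, curls and horizontal vectors are regarded as fields by appending zeros. A field is \emph{admissible} if it is divergence free and vanishes at $z=0,1$. The symbol $\|\cdot\|$ denotes the $L^2$ norm in all variables present. The parameter $\eps$ is always sufficiently small, and constants in $\lesssim$ and $O(\cdot)$ do not depend on it.

\subsection{Patterns and their modulation}

Consider the Boussinesq equations between rigid conducting plates,
\begin{equation}\label{bous}
\D_tU+B(U,U)+\nabla p=\sD\Delta U+\sC U,\qquad \dv U=0,\qquad U|_{z=0,1}=0 .
\end{equation}
Here $U_4$ is the deviation from the conduction temperature, $\sD=\operatorname{diag}(\mathrm{Pr},\mathrm{Pr},\mathrm{Pr},1)$, and $\sC U=(0,0,\mathrm{Pr}\,\mathrm{Ra}\,U_4,U_3)$. The Prandtl and Rayleigh numbers are fixed and positive.

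Let $m=1$ for rolls and $m=2$ for cellular patterns such as squares or hexagons. The \emph{cell} is $\cC=(\R/2\pi\Z)^m\times(0,1)$, with coordinates $(\theta,z)$ and normalized measure, and $\la\cdot\ra$ is the mean over $\cC$. We call fields and scalars on $\cC$ \emph{even} or \emph{odd} according to their parity under the reflection
\[
(U_h,U_3,U_4,p)(\theta,z)\longmapsto(-U_h,U_3,U_4,p)(-\theta,z).
\]
Subscripts $e$ and $o$ denote even and odd parts. Constant horizontal vectors are odd.

\begin{ass}\label{ass1}
There are an open set $\mathcal K$ of real $m\times2$ matrices of rank $m$, and a smooth even function $\bar Z=(\bar U,\bar p)(K;\theta,z)$ with $\la\bar p\ra=0$, such that $\bar Z(K;Kx,z)$ is a steady solution of \eqref{bous} for each $K\in\mathcal K$. The $m$ columns of $q:=\D_\theta\bar U$ are linearly independent functions.
\end{ass}

For $\xi\in\R^2$ put $\nabla_{K,\xi}=(K^T\nabla_\theta+i\xi,\D_z)$, and define $\dv_{K,\xi}$, $\Delta_{K,\xi}$, $B_{K,\xi}$ accordingly. We omit $\xi$ when it is zero. The linearization about the pattern is
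\[
\cL_{K,\xi}V=-\sD\Delta_{K,\xi}V-\sC V+B_{K,\xi}(\bar U,V)+B_K(V,\bar U),
\]
and the Bloch eigenvalue problem on $\cC$, with $V=0$ at the plates, is
\begin{equation}\label{bloch}
\lambda V+\cL_{K,\xi}V+\nabla_{K,\xi}p=0,\qquad \dv_{K,\xi}V=0 .
\end{equation}
The constraint implies $\xi\cdot\la V_h\ra=0$, so the limit $\xi\to0$ depends on the direction of approach (see \cite{Mi}). For a subspace $G\subset\R^2$, let $L_G$ be $-\cL_K$ followed by the orthogonal projection in $L^2(\cC)$ onto the complement of the fields $\nabla_Kp+g$, $g\in G$. Its domain consists of the $H^2$ fields in that complement which vanish at the plates. After complexification, its eigenvalue problem is
\begin{equation}\label{limit}
\lambda V+\cL_KV+\nabla_Kp+g=0,\qquad\dv_KV=0,\qquad g\in G,\qquad\la V_h\ra\perp G .
\end{equation}
The case $G=\{0\}$ is \eqref{bloch} at $\xi=0$, and we then write $L_0$. A line $G$ gives the limit $\xi\to0$ along $G$.

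\begin{ass}\label{ass2}
For each $K\in\mathcal K$:

{\rm(i)} If $\dim G\le1$, the only spectrum of $L_G$ in $\Re\lambda\ge0$ is the eigenvalue $0$, with algebraic multiplicity $m$.

{\rm(ii)} For some $c>0$, all eigenvalues of \eqref{bloch} satisfy $\Re\lambda\le-c\min\{1,\dist(\xi,K^T\Z^m)^2\}$.
\end{ass}

This is the usual condition of diffusive spectral stability, the counterpart of the stability assumption in \cite{MZ}. For rolls it is the nondegenerate form of the statement that the wavenumber lies inside the \emph{Busse balloon}, the stability region computed numerically in \cite{BC}.

The modulation equations come from a cell problem. Let $H^1_*(\cC)$ denote the $H^1$ scalars with mean zero, and set
\[
\cX=(H^2\cap H^1_0)(\cC)^4\times H^1_*(\cC),\qquad\cY=L^2(\cC)^4\times H^1_*(\cC).
\]
We identify a field $F$ with $(F,0)\in\cY$. For $Z=(W,\varpi)\in\cX$ and $j=1,2$ define
\begin{align*}
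\sS Z&=(\cL_KW+\nabla_K\varpi,\ \dv_KW),\\
\sS^jZ&=\big(-2\sD(K^T\nabla_\theta)_jW+\bar U_jW+\varpi e_j,\ W_j-\la W_j\ra\big).
\end{align*}
By Lemma \ref{l:cell} below, for $f\in\cY$ and $\Re\lambda\ge0$ the problem
\begin{equation}\label{cell}
\sS Z+\lambda W+q\omega=f,\qquad\la q^TW\ra=0
\end{equation}
has a unique solution $(Z,\omega)\in\cX\times\C^m$. We write
\[
Z=\sR_\lambda f,\qquad\omega=\ell_\lambda f,\qquad\la W_h\ra=\sJ_\lambda f .
\]
Thus $\ell_\lambda f$ is the drift of the phase and $\sJ_\lambda f$ is the mass flux caused by a force $f$. The $2\times2$ \emph{mobility matrix} $M(K,\lambda)$ is the restriction of $\sJ_\lambda$ to constant horizontal forces.

Now let $T=\eps^2t$ and $X=\eps x$, and seek a solution close to
\begin{equation}\label{mod}
\bar U\big(\nabla\Theta(T,X);\,\Theta(T,X)/\eps,\,z\big),
\end{equation}
with an additional large-scale pressure $P(T,X)$. The distortion of the pattern exerts at order $\eps$ the force
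\begin{equation}\label{Hdef}
\sH(K)\nabla^2\Theta:=\sD q\,\Delta\Theta-\sum_j\sS^j\,\D_K\bar Z[\D_{X_j}\nabla\Theta].
\end{equation}
The \emph{Cross--Newell equations} are
\begin{equation}\label{CN}
\D_T\Theta=\ell_0(\sH\nabla^2\Theta-\nabla P),\qquad\dv_X\sJ_0(\sH\nabla^2\Theta-\nabla P)=0,
\end{equation}
with all coefficients evaluated at $K=\nabla\Theta$. The first is the phase diffusion equation and the second is conservation of mass. Representing the flux by a stream function and eliminating $P$ gives the form used in \cite{CN,NPS}.

\subsection{Expansion to all orders}

Fix a flat two-dimensional torus $\TT$, let $1/\eps$ be an integer, and consider \eqref{bous} in the periodic layer $\Omega_\eps=\eps^{-1}\TT\times(0,1)$. A \emph{phase} is a lift $\Theta$ to $\R^2$ of a smooth map $\TT\to(\R/2\pi\Z)^m$, with $\nabla\Theta\in\mathcal K$. Then \eqref{mod} is well defined on $\Omega_\eps$.

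\begin{theorem}\label{t:asym}
Under Assumptions \ref{ass1} and \ref{ass2}, system \eqref{CN} has a smooth local solution for every initial phase.

Let $(\Theta,P)$ be any smooth solution on $[0,T_0]$ with $\nabla\Theta\in\mathcal K$. Let $N\ge3$ and $\vp_0\in C^\infty(\TT;\R^m)$. There are smooth functions of $(\eps,T,X)$ and $(\eps,T,X,\theta,z)$, respectively,
\begin{equation}\label{exp}
\Theta^\eps=\Theta+O(\eps^2),\qquad\cU^\eps=\bar U(\nabla\Theta)+\eps U_1+O(\eps^2),
\end{equation}
and admissible fields
\[
U^{\eps,N}(t,x,z)=\cU^\eps(T,X,\Theta^\eps/\eps,z)+O(\eps^N)
\]
which solve \eqref{bous}, with a suitable pressure, up to a residual $O(\eps^N)$. Both $O(\eps^N)$ bounds hold in $H^2(\Omega_\eps)$, uniformly for $t\in I_\eps:=[0,T_0/\eps^2]$. The corrector $U_1$ is odd and is the field part of $\sR_0(\sH\nabla^2\Theta-\nabla P)$. At $T=0$ we have $\Theta^\eps=\Theta+\eps^2\vp_0$.
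\end{theorem}

\subsection{Stability and validity}

Fix such a solution $(\Theta,P)$. Pressure acts instantaneously across the whole layer, so the following condition on the pattern as a whole arises.

\begin{ass}\label{ass3}
For $0\le T\le T_0$ and $\Re\lambda\ge0$, the only solutions $\hat P:\TT\to\C$ of
\begin{equation}\label{meanflow}
\dv_X\big(M(\nabla\Theta(T,X),\lambda)\nabla_X\hat P\big)=0
\end{equation}
are constants.
\end{ass}

By \emph{standard rolls} we mean a family with $m=1$, $K=k^T$ and $\bar U_h$ parallel to $k$, which is equivariant under horizontal rotations.

\begin{proposition}\label{p:auto}
Let Assumptions \ref{ass1} and \ref{ass2} hold.

{\rm(i)} Each $K_0\in\mathcal K$ has a neighborhood such that Assumption \ref{ass3} holds whenever $\nabla\Theta$ takes its values there.

{\rm(ii)} For standard rolls, $M$ has the eigenvectors $k$, $k^\perp$, with eigenvalues $m_\parallel(|k|,\lambda)$, $m_\perp(|k|,\lambda)$. Let $J$ be a compact interval of wavenumbers such that, for each $\Re\lambda\ge0$, the convex hull of $m_\parallel(J,\lambda)\cup m_\perp(J,\lambda)$ omits $0$. Then Assumption \ref{ass3} holds whenever $|\nabla\Theta|\in J$. Every wavenumber of the family is interior to such an interval.
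\end{proposition}

\begin{remark}
Part (ii) puts no restriction on the direction of the rolls. They can turn through any angle while $|\nabla\Theta|$ stays in $J$. For example, compose $k\cdot X$ with the rotation by an angle $\alpha(|X|)$, where $\alpha$ is constant near $0$ and vanishes outside a disc, and $r\alpha'(r)$ is small.
\end{remark}

Let $\cL^\eps$ be the linearization of $B(U,U)-\sD\Delta U-\sC U$ at $\cU^\eps(T,X,\Theta^\eps/\eps,z)$. The main step is a bound without loss for
\begin{equation}\label{lin}
\D_tV+\cL^\eps V+\nabla p=F,\qquad V\text{ admissible},
\end{equation}
on the whole diffusive time interval.

\begin{theorem}\label{t:lin}
Under Assumptions \ref{ass1}, \ref{ass2} and \ref{ass3}, solutions of \eqref{lin} on $I_\eps\times\Omega_\eps$ satisfy
\[
\sup_{t\in I_\eps}\|V(t)\|_{H^1}\lesssim\|V(0)\|_{H^1}+\|F\|_{L^1_tL^2}+\|F\|_{L^2_tL^2}.
\]
\end{theorem}

A sharper form of this estimate gives our main result.

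\begin{theorem}\label{t:main}
Under Assumptions \ref{ass1}, \ref{ass2} and \ref{ass3}, for each $N\ge3$ there is $\eta_0>0$, independent of $\eps$, with the following property. If $U(0)$ is admissible and
\[
\eta:=\|U(0)-U^{\eps,N}(0)\|_{H^1(\Omega_\eps)}\le\eta_0,
\]
then the strong solution of \eqref{bous} exists for $0\le t\le T_0/\eps^2$, and
\begin{equation}\label{mainbd}
\sup_{0\le t\le T_0/\eps^2}\|U(t)-U^{\eps,N}(t)\|_{H^1(\Omega_\eps)}\lesssim\eta+\eps^{N-2}.
\end{equation}
\end{theorem}

For the leading-order description, the data need not contain the correctors of Theorem \ref{t:asym}.

\begin{corollary}\label{c:data}
Under the same assumptions, let $K=\nabla\Theta(0,X)$. Let $Y(X,\theta,z)$ be any smooth field that vanishes at the plates and satisfies the incompressibility conditions
\begin{equation}\label{compat}
\dv_KY=-\dv_X\bar U_h(K),\qquad\dv_X\la Y_h\ra=0 .
\end{equation}
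Let $U(0)$ be admissible, and let $\eta$ be its distance in $H^2(\Omega_\eps)$ from $(\bar U(K)+\eps Y)|_{\theta=\Theta(0,X)/\eps}$. If $\eta$ is below a threshold independent of $\eps$, then the strong solution exists on $I_\eps$ and
\[
\big\|U-\bar U(\nabla\Theta;\Theta/\eps,z)\big\|_{L^\infty(I_\eps\times\Omega_\eps)}\lesssim\eps+\eta .
\]
\end{corollary}

Data with $\eta=0$ are given after Lemma \ref{l:pot}. Since $\eta_0$ does not depend on the aspect ratio, we can also let the layer become infinite.

\begin{corollary}\label{c:infinite}
Under Assumptions \ref{ass1} and \ref{ass2}, each pattern $\bar U(K;Kx,z)$ is nonlinearly stable in $\R^2\times(0,1)$. That is, for admissible $V_0$ sufficiently small in $H^1$, \eqref{bous} has a global strong solution $\bar U+V$ with $V(0)=V_0$,
\[
\sup_{t\ge0}\|V(t)\|_{H^1}\lesssim\|V_0\|_{H^1},\qquad\lim_{t\to\infty}\|V(t)\|_{L^4}=0 .
\]
\end{corollary}

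Finally, Assumption \ref{ass3} is necessary, except possibly for $\Re\lambda=0$. The same statement applies at any $T<T_0$ taken as the initial time.

\begin{proposition}\label{p:nec}
Let Assumptions \ref{ass1} and \ref{ass2} hold. If \eqref{meanflow} has a nonconstant solution at $T=0$ with $\Re\lambda>0$, then the conclusion of Theorem \ref{t:main} is false.
\end{proposition}

\subsection{Discussion and open problems}

The closest earlier result is \cite{MZ}, where the modulation equation is scalar, local and of first order. Second-order phase equations were justified in one dimension by Melbourne and Schneider \cite{MS} for the Ginzburg--Landau equation, and by Doelman, Sandstede, Scheel and Schneider \cite{DSSS} for small modulations of reaction--diffusion waves. One-dimensional first-order modulation systems with a conservation law are treated in \cite{NR,HRS}. The role of mean flows in convection was recognized by Siggia and Zippelius \cite{SZ}. We know of no earlier justification of \eqref{CN} from the fluid equations, even for small distortions.

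Nonlinear diffusive stability under localized perturbations was proved by Schneider \cite{S} for Taylor vortices, by Uecker \cite{U} for planar Swift--Hohenberg rolls, and by Melinand and Rodrigues \cite{MR} for doubly periodic reaction--diffusion waves. None of these problems has a two-dimensional mean flow. Corollary \ref{c:infinite} appears to be the first such result for the three-dimensional convection layer, and it needs no weighted or $L^1$ hypothesis.

As in \cite{MZ}, we combine a high-order expansion with a linear estimate. The estimate is obtained differently, without Floquet transformations or Kreiss symmetrizers. We lift the perturbation to a function of $(x,\theta)$ and reduce it by the bordered problem \eqref{cell}. Both devices are adapted from the theory of perturbed periodic Schr\"odinger operators \cite{GMS}. Parity then removes all terms of order $\eps$ from the phase equation and the flux, which brings the growth rate down to $O(\eps^2)$. It also removes the quadratic self-interaction of the translation modes, a cancellation familiar from \cite{S,U}. What remains of the nonlinearity is controlled by Ladyzhenskaya's two-dimensional inequality.

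Our results are conditional on spectral stability, as are those of \cite{MZ}. We do not verify Assumption \ref{ass2} for specific parameters, nor decide whether Assumption \ref{ass3} holds for every pattern inside the Busse balloon. Side walls and defects remain open.

\section{Asymptotic solutions}\label{s:asym}

Assumptions \ref{ass1} and \ref{ass2} are in force from now on. Put $\tilde q=q\la q^Tq\ra^{-1}$. Each $Z=(W,\varpi)\in\cX$ splits as
\begin{equation}\label{split}
Z=\D_\theta\bar Z\,\vp+Z',\qquad\vp=\la\tilde q^TW\ra,\qquad Z'=(W',\varpi'),\qquad\la q^TW'\ra=0 .
\end{equation}
The function $\D_\theta\bar Z$ is odd, $\sS\D_\theta\bar Z=0$, and $\la q\ra=0$. The operator $\sS$ preserves parity and each $\sS^j$ reverses it.

\begin{lemma}\label{l:cell}
For $\Re\lambda\ge0$, problem \eqref{cell} is uniquely solvable. The solution operator is smooth in $K$ and analytic in $\lambda$, and it preserves smoothness in $(\theta,z)$. The operator $\sR_\lambda$ preserves parity, and $\ell_\lambda$, $\sJ_\lambda$ vanish on even functions. Moreover,
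\begin{gather}
\xi\cdot M(K,\lambda)\xi\ne0\quad\text{for }\xi\in\R^2\setminus\{0\},\label{ell}\\
\D_K\bar Z[K']=-\sR_0\sum_j\sS^j\D_\theta\bar Z\,K'e_j .\label{dK}
\end{gather}
\end{lemma}

\begin{proof}
The Stokes system on $\cC$ is an isomorphism $\cX\to\cY$, so \eqref{cell} is Fredholm of index zero. If $f=0$, then $(\lambda-L_0)W=-q\omega$. By Assumption \ref{ass2}(i), $W$ lies in the span of $q$. Hence $W=0$, and then $\omega=0$ and $\varpi=0$. This proves solvability. Smoothness follows by inversion and elliptic regularity, and the parity statements follow from uniqueness.

Suppose that $\xi\cdot M\xi=0$, and solve \eqref{cell} with $f=\xi$. Then $W$ is in the domain of $L_G$ for $G=\R\xi$, and $(\lambda-L_G)W=-q\omega$. As before, $W=0$. The mean of the equation now gives $\xi=0$, which proves \eqref{ell}. To obtain \eqref{dK}, differentiate the equation for $\bar Z$ in $K$ and note that $\D_K\bar Z$ is even.
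\end{proof}

Write $\sH_\xi\vp=\sH(\vp\otimes\xi\otimes\xi)$ and $M_0=M(K,0)$. Eliminating $P$ from \eqref{CN} leads to the $m\times m$ symbol
\[
a(K,\xi)=\ell_0\sH_\xi-\frac{(\ell_0\xi)\,\xi^T\sJ_0\sH_\xi}{\xi\cdot M_0\xi},
\]
which is homogeneous of degree two.

\begin{lemma}\label{l:parab}
For $\xi\neq0$, the eigenvalues of $a(K,\xi)$ have positive real part.
\end{lemma}

\begin{proof}
Let $|\xi|=1$. Consider \eqref{bloch} at frequency $s\xi$ with $\lambda=s^2\nu$, where $s\neq0$ is small and $\nu$ is bounded. Write $p=\varpi+\la p\ra$ and $is\la p\ra=s^2\beta$. With \eqref{split}, the problem becomes
\[
\sS Z'+q\omega=-is\sum_j\xi_j\sS^jZ-s^2(\sD W+\nu W'+\beta\xi),\qquad\omega=s^2\nu\vp,\qquad\xi\cdot\la W'_h\ra=0 .
\]
By Lemma \ref{l:cell}, the first equation determines $(Z',\omega)$ linearly from $(\vp,\beta)$, and analytically in $(s,\nu)$. By \eqref{dK}, \eqref{Hdef} and parity,
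\[
(Z',\omega)=is\big(\D_K\bar Z[\vp\otimes\xi],0\big)-s^2(\sR_0,\ell_0)(\sH_\xi\vp+\beta\xi)+O(s^3).
\]
The term of order $s$ is even and carries no flux. After division by $s^2$, the two remaining equations are therefore
\[
\nu\vp+\ell_0(\sH_\xi\vp+\beta\xi)=O(s),\qquad\xi\cdot\sJ_0(\sH_\xi\vp+\beta\xi)=O(s).
\]
At $s=0$ the determinant of this linear system in $(\vp,\beta)$ is $(\xi\cdot M_0\xi)\det(\nu+a)$. By Hurwitz's theorem, each of its zeros is a limit of numbers $\nu_s$ such that $s^2\nu_s$ is an eigenvalue of \eqref{bloch}. Assumption \ref{ass2}(ii) gives $\Re\nu_s\le-c$.
\end{proof}

\begin{lemma}\label{l:slow}
Let $K(T,X)$ be smooth on $\R\times\TT$, with bounded derivatives and with values in a compact subset of $\mathcal K$. Let $\cQ$ be $\sH(K)\nabla_X^2$ plus terms of lower order whose coefficients are bounded with all their derivatives. Consider
\begin{equation}\label{slow}
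(\D_T+\Gamma)\vp=\ell_0(\cQ\vp-\nabla P+f),\qquad\dv_X\sJ_0(\cQ\vp-\nabla P+f)=0,
\end{equation}
where $f$ has values in $\cY$. The map from $\cQ\vp+f$ to $\nabla P$ is bounded on every $H^s(\TT)$. There is $\Gamma_0$ such that, uniformly for $\Gamma\ge\Gamma_0$ and $\vp\in H^1(\R;H^2)$,
\begin{equation}\label{slowbd}
\|\vp\|_{L^\infty L^2}+\|\vp\|_{L^2H^1}+\Gamma^{1/2}\|\vp\|_{L^2L^2}\lesssim\|f\|_{L^1L^2+L^2H^{-1}} .
\end{equation}
On bounded time intervals, the Cauchy problem is well posed in $L^2H^{s+2}\cap H^1H^s$ for every $s$ and $\Gamma$. Here arbitrary sources in $L^2H^s$ may be added to the phase equation and to the flux.
\end{lemma}

\begin{proof}
The matrix $M_0$ is real, so by \eqref{ell} its symmetric part is definite. Thus $\dv M_0\nabla$ is invertible modulo constants, and $\nabla(\dv M_0\nabla)^{-1}\dv$ is a classical pseudodifferential operator of order zero \cite{T}. Eliminating $P$ gives $(\D_T+\Gamma+\cA)\vp=\tilde f$. Here $\cA$ has order two and principal symbol $a$, and $f\mapsto\tilde f$ has order zero.

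By Lemma \ref{l:parab}, Lyapunov's equation $\sigma a+a^*\sigma=|\xi|^2$ has a smooth solution $\sigma\ge2c>0$, homogeneous of degree zero. Let $\Sigma=\Sigma_1^*\Sigma_1+c$, where $\Sigma_1$ has principal symbol $(\sigma-c)^{1/2}$. Then $\Sigma\ge c$, and $\Sigma\cA+\cA^*\Sigma+\Delta$ has order one. For large $\Gamma$ it follows that
\[
\frac d{dT}(\Sigma\vp,\vp)+\frac12\|\vp\|_{H^1}^2+c\Gamma\|\vp\|^2\le2|(\Sigma\vp,\tilde f)| .
\]
Integration gives \eqref{slowbd}. The same inequality holds after conjugation by $(1-\Delta)^{s/2}$, and for the adjoint problem. Well-posedness follows by the usual duality argument.
\end{proof}

Fix $\rho\in C_c^\infty(0,1)$ with $\int\rho=1$.

\begin{lemma}\label{l:pot}
Let $Y$ be a field on $\cC$ with $\dv_KY=0$ and $Y_3=0$ at the plates. Its velocity is $\nabla_K\times\sA[Y]+\rho\la Y_h\ra$, where $\sA[Y]$ vanishes at the plates. The map $\sA$ is linear, bounded on each $H^j(\cC)$, and smooth in $K$.
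\end{lemma}

\begin{proof}
The flux $Q(\theta)=\int_0^1Y_h\,dz$ satisfies $\dv_KQ=0$. By Fourier series, $Q-\la Q\ra=\nabla_K\times(\psi_0e_3)$ for a scalar $\psi_0(\theta)$ of mean zero. Put $(\psi_1,\psi_2)=\int_0^z(Y_h-\rho Q)\,dz$ and $\sA[Y]=(\psi_2,-\psi_1,\rho\psi_0)$.
\end{proof}

In particular, $Y=\nabla_X\times\sA[\bar U]$ satisfies \eqref{compat}. With this choice the velocity of $(\bar U+\eps Y)|_{\theta=\Theta/\eps}$ is an exact curl, so one may take $\eta=0$ in Corollary \ref{c:data}.

\begin{proof}[Proof of Theorem \ref{t:asym}]
({\it Local existence.}) Eliminate $P$ and write \eqref{CN} as $\D_T\Theta=\mathcal G(\Theta)$, with initial phase $\Theta_0$. Consider the space of $\vp\in L^2(0,1;H^5)\cap H^1(0,1;H^3)$ with $\vp(0)=0$, which embeds in $C([0,1];H^4)$. The map $\vp\mapsto\D_T\vp-\mathcal G(\Theta_0+\vp)$ is smooth from a neighborhood of zero into $L^2H^3$. Its derivative at zero is invertible by Lemma \ref{l:slow}. It therefore attains the value $-1_{\{T>T_1\}}\mathcal G(\Theta_0)$ when $T_1$ is small, which gives a solution on $[0,T_1]$. By the implicit function theorem, the solution depends smoothly on translations of $\Theta_0$. So it is smooth in $X$, and then in $T$ by the equation.

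({\it Profiles.}) For the moment let $\Theta$ and $P$ be arbitrary smooth functions with $K=\nabla\Theta\in\mathcal K$. Let $\nabla^\eps=(K^T\nabla_\theta+\eps\nabla_X,\D_z)$. We solve
\begin{equation}\label{formal}
\begin{gathered}
\eps^2\D_TU+\omega\cdot\nabla_\theta U+(u\cdot\nabla^\eps)U+\nabla^\eps\varpi+\eps\nabla_XP=\sD\Delta^\eps U+\sC U,\\
\dv^\eps U=\eps\dv_X\la U_h\ra
\end{gathered}
\end{equation}
by formal series
\[
(U,\varpi)=\bar Z(K)+\sum_{j\ge1}\eps^jZ_j,\qquad\omega=\sum_{j\ge1}\eps^j\omega_j,\qquad\la q^TU\ra=0 .
\]
The mean of the second equation holds identically. At order $\eps^j$ we obtain \eqref{cell} for $(Z_j,\omega_j)$, with $\lambda=0$ and a right side determined by earlier terms. For $j=1$ the right side is $\sH\nabla^2\Theta-\nabla P$. Hence all terms are uniquely determined, and each is a smooth function of finitely many $(T,X)$-derivatives of $\nabla\Theta$ and $\nabla P$.

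System \eqref{formal} is invariant under the reflection combined with $(\eps,\omega)\mapsto(-\eps,-\omega)$. By uniqueness, $Z_j$ has parity $(-1)^j$, and $\omega$ and $\la U_h\ra$ contain only odd powers of $\eps$.

({\it Phase and pressure.}) On setting $\theta=\Theta/\eps$, we get a formal solution of \eqref{bous} provided that
\[
\D_T\Theta=\omega/\eps,\qquad\dv_X\la U_h\ra/\eps=0 .
\]
These equations are \eqref{CN} plus a series in $\eps^2$. Replace $(\Theta,P)$ by the given solution plus $\sum_{j\ge1}\eps^{2j}(\Theta_{2j},P_{2j})$. Each $(\Theta_{2j},P_{2j})$ must solve the linearization of \eqref{CN}, with known smooth sources in the phase equation and in the flux. Lemma \ref{l:slow} supplies smooth solutions on $[0,T_0]$; its proof applies to any lower-order terms in these two equations. We take $\Theta_2(0)=\vp_0$ and $\Theta_{2j}(0)=0$ for $j>1$.

({\it Truncation.}) Truncating at a high order defines $\Theta^\eps$ and $\cU^\eps$. The residual and the divergence $g$ of the resulting field on $\Omega_\eps$ are then smaller than any prescribed power of $\eps$, with all derivatives. The function $g_0=\int_0^1g\,dz$ has mean zero. The velocity
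\[
\Big(\rho\nabla_x\Delta_x^{-1}g_0,\ \int_0^z(g-\rho g_0)\,dz\Big)
\]
vanishes at the plates, has divergence $g$, and has $H^j$ norm $\lesssim\eps^{-1}\|g\|_{H^j}$. Subtracting it gives $U^{\eps,N}$.
\end{proof}

If $\Theta=KX$, $P=0$ and $\vp_0=0$, all correctors vanish and $U^{\eps,N}$ is the exact pattern.

\section{Linear estimates}\label{s:lin}

We now impose Assumption \ref{ass3} as well. In this section Sobolev norms refer to the space variables, and are taken in $L^2$ with respect to $t$ when time is present.

We use the Stokes estimate, for $V$ vanishing at the plates,
\begin{equation}\label{stokes}
\|V\|_{H^2}+\|\nabla p\|\lesssim\|-\sD\Delta V+\nabla p\|+\|\dv V\|_{H^1}+\|V\| .
\end{equation}
It holds in the infinite layer and, uniformly in $\eps$, in $\Omega_\eps$. It follows by summing the local estimates of \cite[Ch.~IV]{G} over unit boxes, in each of which the pressure minus its mean is bounded by $\|\nabla p\|_{H^{-1}}$.

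Suppose that $V$ is admissible, $\Re\lambda\ge0$, and $(\lambda+\cL^\eps)V+\nabla p=F$ at a fixed time. Pairing with $V$ gives
\[
|\lambda|\|V\|^2+\|\nabla V\|^2\lesssim(\|F\|+\|V\|_{H^1})\|V\|.
\]
With \eqref{stokes}, this provides a constant $R_0$, depending only on bounds for the coefficients, such that
\begin{equation}\label{crude}
\|V\|_{H^2}+|\lambda|\|V\|+\|\nabla p\|\lesssim\|F\|+1_{\{|\lambda|\le R_0\}}\|V\| .
\end{equation}

Write $K=\nabla\Theta(T,X)$. By \eqref{ell}, the operator $\dv M(K,\lambda)\nabla$ is elliptic for all $\Re\lambda\ge0$. Its index is zero, by homotopy to $\lambda=0$. So Assumption \ref{ass3} makes it invertible modulo constants. By compactness, uniformly in $T$ and in $|\lambda|\le R_0$, $\Re\lambda\ge0$,
\begin{equation}\label{darcy}
\dv(M(K,\lambda)\nabla\hat P)=\dv g\quad\Longrightarrow\quad\|\nabla\hat P\|\lesssim\|g\| .
\end{equation}
This statement is the same in the variables $X$ and $x$, and it persists under small uniform changes of $K$.

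We may therefore extend the functions in \eqref{exp} to all $T\in\R$, keeping \eqref{exp}, \eqref{darcy} and the parity of $U_1$. To do so, extend them smoothly to a slightly larger interval, and compose with a smooth map from $\R$ into that interval which is the identity on $[0,T_0]$ and constant for large $|T|$. Equation \eqref{CN} is not used in the rest of this section, and $P$ will denote the large-scale pressure of a perturbation.

\subsection{The two-scale lift}

Let $\Psi(t,x)=\Theta^\eps(T,X)/\eps$. Choose $0<c_0\le1$ with $|\nabla_x(n\cdot\Psi)|\ge c_0|n|$ for $n\in\Z^m$, and put $\delta_0=c_0/40$. Fix a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[3/2,\infty)$. Define the Fourier multipliers
\[
\chi_\delta=\chi(|D_x|/\delta),\qquad\chi^t_\delta=\chi(|D_t|/\delta),\qquad\kappa_\delta=\chi^t_\delta\chi_\delta,\qquad\mu=(\eps^2-\Delta_x)^{1/2}.
\]
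We take $0<\delta\le\delta_0$, and then $\eps$ small in terms of $\delta$. Until $\delta$ is fixed, any dependence of constants on it is shown by a subscript. We write $O(\eps^\infty)$ for a bound by every power of $\eps$.

A \emph{slow coefficient} is a function $b(T,X)$, with values in the bounded operators between two Hilbert spaces, all of whose derivatives are bounded uniformly in $\eps$. Expanding $b$ in a Fourier series in $X$ shows that, from $H^{-s}_x$ to $H^s_x$ for every $s$,
\begin{equation}\label{comm}
[b,\chi_\delta]=O_\delta(\eps),\qquad\chi_{\delta/2}\,b\,(1-\chi_\delta)=O_\delta(\eps^\infty),\qquad(1-\chi_{2\delta})\,b\,\chi_\delta=O_\delta(\eps^\infty).
\end{equation}
Taylor's formula in $T$ gives the corresponding bounds for $\chi^t_\delta$, with $\eps^2$ in place of $\eps$.

For functions $W(t,x,\theta,z)$ and $V(t,x,z)$ define
\[
W^\flat=W|_{\theta=\Psi},\qquad V^\sharp=\sum_{n\in\Z^m}e^{in\cdot(\theta-\Psi)}V .
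\]
These operations are adjoint, and $V^\sharp$ is a distribution supported on $\theta=\Psi$. If $b(t,x,\theta,z)$ is smooth and $\D$ is a derivative in $t$ or $x$, then
\begin{equation}\label{rules}
(b^\flat V)^\sharp=bV^\sharp,\qquad(\D V)^\sharp=(\D+\D\Psi\cdot\nabla_\theta)V^\sharp,\qquad\la V^\sharp\ra=\int_0^1V\,dz .
\end{equation}

\begin{lemma}\label{l:trace}
Uniformly in $t$, and for $j=0,1,2$,
\begin{equation}\label{trace}
\|W^\flat\|\lesssim\|W\|_{H^2_xL^2(\cC)},\qquad\|V^\sharp\|_{H^{-4}_xH^j(\cC)}\lesssim\|V\|_{H^j}.
\end{equation}
If $W$ has $x$-spectrum in $|\xi|\le9\delta_0$ and $b$ is a slow coefficient acting on $L^2(\cC)$, then
\begin{equation}\label{avg}
\big\|\chi_\delta((bW)^\flat)^\sharp-\chi_\delta(bW)\big\|\le O(\eps^\infty)\|W\| .
\end{equation}
\end{lemma}

\begin{proof}
Let $n\neq0$. Integration by parts in $X$ shows that the Fourier coefficients of $e^{in\cdot\Psi}$ at frequencies $|\xi|\le c_0/2$ are $O((\eps/|n|)^l)$ for every $l$. There are $O(\eps^{-2})$ such frequencies. Hence, if the spectra of $f$ and $g$ lie in one set of diameter at most $c_0/2$,
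\begin{equation}\label{nonstat}
\Big|\int e^{in\cdot\Psi}f\bar g\,dx\Big|\le C_l(\eps/|n|)^l\|f\|\|g\|\quad\text{for every }l.
\end{equation}
If $W$ has its spectrum in such a set, expand it in a Fourier series in $\theta$. Then \eqref{nonstat} and Young's inequality give $\|W^\flat\|^2=(1+O(\eps^\infty))\|W\|^2$. For general $W$, divide the frequency plane into squares of diameter $c_0/2$ and sum by the Cauchy--Schwarz inequality. This proves the first bound in \eqref{trace}.

By duality, $\|V^\sharp\|_{H_x^{-2}L^2}\lesssim\|V\|$. Since $(\nabla_x\Psi)^T$ has a smooth left inverse, \eqref{rules} expresses $\nabla_\theta V^\sharp$ through $(\nabla_xV)^\sharp$ and $\nabla_xV^\sharp$. This proves the second bound.

For \eqref{avg}, the part of $bW$ at frequencies $|\xi|>10\delta_0$ is $O(\eps^\infty)\|W\|$ in $H^2_x$ and may be discarded. The $n$th Fourier coefficient in $\theta$ of the difference is $\sum_{n'\ne n}\chi_\delta\big(e^{i(n'-n)\cdot\Psi}(bW)_{n'}\big)$. Apply \eqref{nonstat} and Young's inequality again.
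\end{proof}

The local phase of a perturbation is measured by
\[
\Phi V:=\int_0^1(\tilde q^\flat)^TV\,dz=\la\tilde q^TV^\sharp\ra .
\]
By \eqref{comm} and \eqref{trace},
\begin{equation}\label{Phi}
\la\tilde q^T\chi_\delta V^\sharp\ra=\chi_\delta\Phi V+O_\delta(\eps)\|V\|\quad\text{in }L^2,
\end{equation}
and likewise with $\kappa_\delta$.

Say that an operator has \emph{degree} $j$ if it has the form $\sum_{|\alpha|\le j}\eps^{j-|\alpha|}b_\alpha\D_x^\alpha$ with slow coefficients $b_\alpha$. Since $\mu=\eps(1-\Delta_X)^{1/2}$, such an operator $\mathcal B$ satisfies
\begin{equation}\label{degree}
\|\mu^{s-j}\mathcal BW\|\lesssim\|\mu^sW\| .
\end{equation}

Let $Z=(W,\varpi)$ be a function of $(t,x)$ with values in $\cX$. The chain rule and \eqref{exp} give
\begin{equation}\label{chain}
\big((\D_t+\cL^\eps)W^\flat+\nabla\varpi^\flat,\ \dv W^\flat-\dv_x\la W_h\ra\big)=\big(\D_tW+(\sS+\sS_1+\sS_2)Z\big)^\flat ,
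\end{equation}
where
\[
\sS_1Z=\sum_j\sS^j\D_{x_j}Z+\eps\big[(\D_T\Theta\cdot\nabla_\theta)W-\sD(\Delta\Theta\cdot\nabla_\theta)W+B_K(U_1,W)+B_K(W,U_1)+(W_h\cdot\nabla_X)\bar U\big].
\]
Thus $\sS_1$ has degree one and \emph{reverses parity}. The operator $\sS_2$ has degree two, and its part of second order in $x$ is $-\sD\Delta_xW$. All coefficients act from $\cX$ to $\cY$.

Write $\D_\gamma=\D_t+\gamma$ for $\gamma\ge0$, and consider on $\R\times\Omega_\eps$ the problem
\begin{equation}\label{weighted}
\D_\gamma V+\cL^\eps V+\nabla p=F,\quad V\text{ admissible},\qquad\cN:=\|V\|_{H^2}+\|\D_\gamma V\|+\|\nabla p\|<\infty .
\end{equation}
Its \emph{fixed-time version} has a number $\lambda$, $\Re\lambda\ge0$, in place of $\D_\gamma$. Functions with values in $\cX$ or $\cY$ are measured below in the norms of those spaces.

\begin{lemma}\label{l:lift}
For a solution of \eqref{weighted}, put $W=\kappa_\delta V^\sharp$ and $P=\kappa_\delta\int_0^1p\,dz$. There is $\varpi$, with spectrum in the support of $\kappa_\delta$, such that $Z=(W,\varpi)$ satisfies $\|Z\|\lesssim\cN$ and
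\begin{gather}
\D_\gamma W+(\sS+\sS_1+\sS_2)Z+\nabla_xP=\kappa_\delta F^\sharp+r,\qquad\dv_x\la W_h\ra=0,\label{lifted}\\
\|r\|_{H^3_x}+\|\mu^{-1}r\|\lesssim_\delta\eps\cN .\label{rbd}
\end{gather}
The same holds at fixed time, with $\chi_\delta$ for $\kappa_\delta$ and without the term $\D_T\Theta$ in $\sS_1$.
\end{lemma}

\begin{proof}
Write $p=p_0+p_1$ with $p_0=\chi_{\delta_0}\int_0^1p\,dz$. By Poincar\'e's inequality in $z$ and Plancherel's theorem, $\|p_1\|_{H^1}+\|\nabla p_0\|\lesssim\cN$. Put $\varpi=\kappa_\delta(p_1^\sharp-\la p_1^\sharp\ra)$. Then \eqref{trace} bounds $Z$. The flux condition holds exactly, because $\la W_h\ra=\kappa_\delta\int_0^1V_h\,dz$.

Apply $\sharp$ and then $\kappa_\delta$ to \eqref{weighted}, using \eqref{rules}. By \eqref{avg}, the term $\kappa_\delta(\nabla p_0)^\sharp$ equals $\kappa_\delta\nabla p_0$ up to $O(\eps^\infty)\cN$. This gives \eqref{lifted}. The other terms of $r$ are commutators
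\[
[b,\kappa_\delta]=[b,\chi^t_\delta]\chi_\delta+\chi^t_\delta[b,\chi_\delta]
\]
applied to $x$-derivatives of $V^\sharp$ and $p_1^\sharp$. The bound in $H^3_x$ follows from \eqref{comm} and \eqref{trace}.

For the second bound, note that $\mu^{-1}\le\eps^{-1}$ and that the time commutator is $O_\delta(\eps^2)$. For the space commutator, use $\mu^{-1}(1-\chi_{\delta/2})=O_\delta(1)$ together with
\[
\chi_{\delta/2}[b,\chi_\delta]=-\chi_{\delta/2}\,b\,(1-\chi_\delta)=O_\delta(\eps^\infty).\qedhere
\]
\end{proof}

\subsection{Medium and high frequencies}

We show that a perturbation is controlled by the forcing and by its slowly varying phase. We first allow the large-scale pressure on the right side too, so that the estimate can be localized.

\begin{lemma}\label{l:loc}
Let $\Re\lambda\ge0$ and $|\lambda|\le R_0$. At each fixed time, for $V\in H^2\cap H^1_0(\Omega_\eps)$ and $p\in H^1(\Omega_\eps)$,
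\[
\|V\|_{H^2}+\|p\|_{H^1}\lesssim_\delta\|(\lambda+\cL^\eps)V+\nabla p\|+\|\dv V\|_{H^1}+\|\chi_\delta\Phi V\|+\Big\|\chi_\delta\int_0^1p\,dz\Big\| .
\]
\end{lemma}

\begin{proof}
First consider the infinite layer, with the coefficients of an exact pattern $\bar U(K;Kx+\theta_0,z)$. A translation removes $\theta_0$. Use the Bloch decomposition
\[
(V,p)=\int e^{i\xi\cdot x}(V_\xi,p_\xi)(Kx,z)\,d\xi,
\]
over those $\xi$ with $|\xi|\le|\xi+K^Tn|$ for all $n\in\Z^m$. By Plancherel's theorem it suffices to prove the estimate for each $(V_\xi,p_\xi)$, with $\nabla_{K,\xi}$ in the equation and in the norms, and with the last two terms replaced by
\[
\chi(|\xi|/\delta)\big(|\la\tilde q^TV_\xi\ra|+|\la p_\xi\ra|\big).
\]
By \eqref{stokes}, this estimate holds if $\|V_\xi\|+\|p_\xi\|$ is added on the right. For large $|\xi|$ the added terms are absorbed. For $(K,\lambda,\xi)$ in a compact set they are removed by Rellich's theorem and a contradiction argument, provided that the right side vanishes only at zero.

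Suppose that it vanishes. If $\xi\ne0$, Assumption \ref{ass2}(ii) gives $V_\xi=0$, and then $\nabla_{K,\xi}p_\xi=0$ gives $p_\xi=0$. If $\xi=0$, Assumption \ref{ass2}(i) puts $V_\xi$ in the span of $q$, and the two mean conditions give $V_\xi=0$ and $p_\xi=0$. This proves the estimate for exact patterns.

On $\eps^{-1}\TT$ take a partition $\sum\zeta_j^2=1$ with bounded overlap, supports of diameter $O(L)$, and derivatives $O(1/L)$, where $L$ is large and fixed. On each support, the coefficients of $\cL^\eps$ and $\Phi$ differ from those of an exact pattern by $O(\eps L^2)$. Apply the estimate just proved to $\zeta_j(V,p)$, square, and sum.

Commutators with derivatives contribute $O(1/L)$ times the left side. The same is true for $\chi_\delta$, since its kernel decays rapidly and $x\mapsto(\zeta_j(x))_j\in\ell^2$ has Lipschitz constant $O(1/L)$. Replacing the kernel on $\R^2$ by its periodization contributes $O_{\delta,L}(\eps^\infty)$. All errors are absorbed by taking $L$ large and then $\eps$ small.
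\end{proof}

\begin{proposition}\label{p:fast}
Uniformly for $\gamma\ge0$, solutions of \eqref{weighted} satisfy
\begin{equation}\label{fast}
\cN\lesssim_\delta\|F\|+1_{\{\gamma\le\delta\}}\|\kappa_\delta\Phi V\| .
\end{equation}
\end{proposition}

\begin{proof}
We first prove the fixed-time estimate
\begin{equation}\label{fastfixed}
\cN\lesssim_\delta\|F\|+1_{\{|\lambda|\le\delta\}}\|\chi_\delta\Phi V\| .
\end{equation}
By \eqref{crude}, we may assume $|\lambda|\le R_0$, and it suffices to estimate $\|V\|$. Apply Lemma \ref{l:lift} with a smaller radius $\delta'\le\delta/2$, to be chosen.

({\it The lifted part.}) By \eqref{degree}, $\|(\sS_1+\sS_2)Z\|\lesssim\delta'\cN$. With \eqref{split}, equation \eqref{lifted} reads
\[
\sS Z'+\lambda W'+q\,\lambda\vp=f-\nabla_xP,\qquad\|f\|\lesssim\|F\|+(\delta'+C_{\delta'}\eps)\cN .
\]
Thus $(Z',\lambda\vp)=(\sR_\lambda,\ell_\lambda)(f-\nabla_xP)$, and the flux condition becomes
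\[
\dv_x(M(K,\lambda)\nabla_xP)=\dv_x\sJ_\lambda f .
\]
By \eqref{darcy}, $\|\nabla_xP\|\lesssim\|f\|$, and so $\|Z'\|+|\lambda|\|\vp\|\lesssim\|f\|$. When $|\lambda|\le\delta$ we estimate $\vp$ by \eqref{Phi} instead. In either case,
\begin{equation}\label{lowpart}
\|W^\flat\|\lesssim\|W\|\lesssim\delta^{-1}\big(\|F\|+(\delta'+C_{\delta'}\eps)\cN\big)+1_{\{|\lambda|\le\delta\}}\|\chi_\delta\Phi V\| .
\end{equation}

({\it The remainder.}) Put $\tilde V=V-W^\flat$ and $\tilde p=p-P-\varpi^\flat$. By \eqref{chain}, \eqref{lifted}, \eqref{rbd} and \eqref{trace},
\[
\|(\lambda+\cL^\eps)\tilde V+\nabla\tilde p\|+\|\dv\tilde V\|_{H^1}\lesssim_{\delta'}\|F\|+\eps\cN .
\]
By \eqref{avg} and $\la\varpi\ra=0$, both $\chi_{\delta'/2}\tilde V^\sharp$ and $\chi_{\delta'/2}\int_0^1\tilde p\,dz$ are $O(\eps^\infty)\cN$. Then \eqref{Phi} gives $\|\chi_{\delta'/2}\Phi\tilde V\|\lesssim_{\delta'}\eps\cN$. Lemma \ref{l:loc} now yields $\|\tilde V\|\lesssim_{\delta'}\|F\|+\eps\cN$. Combine this with \eqref{lowpart} and \eqref{crude}. Taking $\delta'/\delta$ small, and then $\eps$ small, proves \eqref{fastfixed}.

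({\it Time dependence.}) Take a partition $\sum\zeta_j(t)^2=1$ on the scale $L$. The fields $\zeta_jV$ are admissible. Freezing $\cL^\eps$ and $\Phi$ on the support of $\zeta_j$ changes their coefficients by $O(\eps L)$. Apply the Fourier transform in $t$, and use \eqref{fastfixed} with $\lambda=\gamma+i\tau$ and
\[
1_{\{|\lambda|\le\delta\}}\le1_{\{\gamma\le\delta\}}\,\chi(|\tau|/\delta).
\]
Summing the squares gives \eqref{fast} with an error $C_\delta(L^{-1}+\eps L)\cN$, which is absorbed.
\end{proof}

\subsection{Low frequencies}

For functions of $(t,x)$ with values in a Hilbert space, define
\[
|f|_*=\inf\big\{\|f_1\|_{L^1_tL^2_x}+\|\mu^{-1}f_2\|:\ f=f_1+f_2\big\}.
\]
We measure the forcing by
\[
\|F\|_{\cF}=\|F\|+|(\chi_\delta F^\sharp)_o|_* .
\]
Only the odd part of the lift enters the second term. By \eqref{trace},
\begin{equation}\label{Fbd}
\|F\|_\cF\lesssim\|F\|+\|F\|_{L^1_tL^2},\qquad\|F\|_\cF\lesssim\eps^{-1}\|F\| .
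\end{equation}

\begin{proposition}\label{p:low}
Let $\delta$ be sufficiently small, and let $\Gamma_0\eps^2\le\gamma\le\delta$ with $\Gamma_0$ sufficiently large. For a solution of \eqref{weighted}, the phase $\vp=\la\tilde q^T\kappa_\delta V^\sharp\ra$ satisfies
\[
\|\vp\|_{L^\infty_tL^2}+\|\mu\vp\|+\gamma^{1/2}\|\vp\|+\|\D_\gamma\vp\|\lesssim_\delta\|F\|_\cF+\eps\cN ,
\]
uniformly in $\gamma$.
\end{proposition}

\begin{proof}
Take $Z$ and $P$ from Lemma \ref{l:lift}, and split $Z$ by \eqref{split}. We have $\D_\gamma(q\vp)=q\D_\gamma\vp+\eps^2(\D_Tq)\vp$, and we include the last term in $\sS_2Z$. Then \eqref{lifted} becomes
\begin{equation}\label{reduced}
\sS Z'+q\,\D_\gamma\vp=f-\nabla_xP-\sS_1Z-\sS_2Z-\D_\gamma W',
\end{equation}
where $f=\kappa_\delta F^\sharp+r$. By \eqref{rbd},
\[
\|f\|+|f_o|_*\lesssim\cE:=\|F\|_\cF+C_\delta\eps\cN .
\]
We shall estimate the finite quantity
\[
\cI=\|\vp\|_{L^\infty_tL^2}+\|\mu\vp\|+\gamma^{1/2}\|\vp\|+|\D_\gamma\vp|_*+\|Z'_e\|+|Z'_o|_* .
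\]
Each $Y\in\{\vp,Z'_e,Z'_o\}$ is a slow coefficient times $Z$. By \eqref{comm}, it equals $\kappa_{2\delta}Y$ up to an error $O_\delta(\eps^\infty)\cN$, with all derivatives. Bernstein's and Young's inequalities therefore give, up to such errors,
\begin{equation}\label{bern}
\|\mu^{j+1}Y\|\lesssim\delta\|\mu^jY\|,\qquad\|\D_\gamma Y\|\lesssim\delta\|Y\|,\qquad|\D_\gamma Y|_*\lesssim\delta|Y|_*,\qquad\|Y\|\lesssim|Y|_* .
\end{equation}
The last inequality also applies to $\D_\gamma\vp$.

({\it Even part.}) Since $\sS_1$ reverses parity and $\nabla_xP$ is odd, the even part of \eqref{reduced} gives
\[
Z'_e=-\sR_0\sS_1(\D_\theta\bar Z\,\vp)+Z'',\qquad Z''=\sR_0\big(f_e-\sS_1Z'_o-(\sS_2Z)_e-\D_\gamma W'_e\big).
\]
By \eqref{degree} and \eqref{bern},
\[
\|Z''\|\lesssim\cE+\|\mu Z'_o\|+\|\mu^2Z\|+\delta\|Z'_e\|\lesssim\cE+\delta\cI .
\]

({\it Odd part.}) Substitute this into the odd part of \eqref{reduced}. The result is
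\begin{equation}\label{odd}
(Z'_o,\D_\gamma\vp)=(\sR_0,\ell_0)(\cQ\vp-\nabla_xP+g),
\end{equation}
where
\begin{align*}
\cQ\vp&=\sS_1\sR_0\sS_1(\D_\theta\bar Z\,\vp)-\big(\sS_2(\D_\theta\bar Z\,\vp)\big)_o,\\
g&=f_o-\sS_1Z''-(\sS_2Z')_o-\D_\gamma W'_o .
\end{align*}
Again by \eqref{degree} and \eqref{bern},
\[
|g|_*\lesssim\cE+\|Z''\|+\|\mu Z'\|+\delta|Z'_o|_*\lesssim\cE+\delta\cI .
\]
The operator $\cQ$ has degree two. By \eqref{dK} and \eqref{Hdef}, its part of second order is $\sH(K)\nabla_x^2$. Neither $q\vp$ nor $W'_e$ carries a flux, so the flux condition is
\[
\dv_x\sJ_0(\cQ\vp-\nabla_xP+g)=0 .
\]

({\it Conclusion.}) In the variables $(T,X)$, this condition and the second component of \eqref{odd} form the system \eqref{slow}, with $\Gamma=\gamma/\eps^2$ and source $g/\eps^2$. Scaling \eqref{slowbd} back gives
\[
\|\vp\|_{L^\infty_tL^2}+\|\mu\vp\|+\gamma^{1/2}\|\vp\|\lesssim|g|_* .
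\]
Since $|\cQ\vp|_*\lesssim\|\mu\vp\|$, Lemma \ref{l:slow} also gives $|\nabla_xP|_*\lesssim|g|_*$. Then \eqref{odd} bounds $|Z'_o|_*$ and $|\D_\gamma\vp|_*$ by $|g|_*$, while $\|Z'_e\|\lesssim\|\mu\vp\|+\|Z''\|$. Altogether $\cI\lesssim\cE+\delta\cI$, with a constant independent of $\delta$. The proposition follows for small $\delta$.
\end{proof}

\subsection{The Cauchy problem}

Fix $\delta$ as in Proposition \ref{p:low}. For fields on $I_\eps\times\Omega_\eps$ define the Banach norm
\[
\|V\|_\cZ=\inf\big\{\|\vp\|_{L^\infty_tL^2}+\|\mu\vp\|+\|\tilde V\|_{L^\infty_tH^1}+\|\tilde V\|_{L^2_tH^2}\big\},
\]
where the infimum is over decompositions $V=q^\flat\vp+\tilde V$ in which $\vp(t,x)$ has spectrum in $|\xi|\le3\delta$. Clearly $\|V\|_{L^\infty_tH^1}\lesssim\|V\|_\cZ$. In view of \eqref{Fbd}, the next result contains Theorem \ref{t:lin}.

\begin{proposition}\label{p:cauchy}
Solutions of \eqref{lin} on $I_\eps$ satisfy $\|V\|_\cZ\lesssim\|V(0)\|_{H^1}+\|F\|_\cF$.
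\end{proposition}

\begin{proof}
({\it Estimate on the line.}) Consider \eqref{weighted} with $\Gamma_1\eps^2\le\gamma\le\delta$, where $\Gamma_1\ge\Gamma_0$ is to be chosen. Let $\psi=\kappa_{2\delta}\vp$, with $\vp$ as in Proposition \ref{p:low}. By Lemma \ref{l:pot}, the field
\[
E\psi=\big(\curl((\D_\theta\sA[\bar U])^\flat\psi),\ q_4^\flat\psi\big)
\]
is admissible. It differs from $q^\flat\psi$ by a combination of $\nabla_x\psi$ and $\eps\psi$ with smooth bounded coefficients. Since $\sS\D_\theta\bar Z=0$ and $\psi$ has bounded spectrum, \eqref{chain} gives
\[
\big\|(\D_\gamma+\cL^\eps)E\psi+\nabla((\D_\theta\bar p)^\flat\psi)\big\|\lesssim\|\D_\gamma\vp\|+\|\mu\vp\| .
\]
By \eqref{avg} and \eqref{Phi}, both $\kappa_{\delta/2}\Phi E\psi$ and $\kappa_{\delta/2}\Phi V$ equal $\kappa_{\delta/2}\vp$ up to $O(\|\mu\vp\|+\eps\cN)$.

Apply Proposition \ref{p:fast}, with radius $\delta/2$, to $V'=V-E\psi$. Together with Proposition \ref{p:low}, this gives
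\begin{equation}\label{apriori}
\|\psi\|_{L^\infty_tL^2}+\|\mu\psi\|+\gamma^{1/2}\|\psi\|+\|V'\|_{H^2}+\|\D_\gamma V'\|\lesssim\|F\|_\cF+\eps\cN .
\end{equation}
Proposition \ref{p:fast} also gives $\cN\lesssim\|F\|+\|\psi\|+\|V'\|$. Hence
\[
\eps\cN\lesssim(\eps+\Gamma_1^{-1/2})(\|F\|_\cF+\eps\cN),
\]
with a constant independent of $\Gamma_1$. Fix $\Gamma_1$ large. Then $\eps\cN\lesssim\|F\|_\cF$, and this term can be dropped from \eqref{apriori}. The last two terms on the left of \eqref{apriori} control $\|V'\|_{L^\infty_tH^1}$. We conclude that
\begin{equation}\label{line}
\|V|_{I_\eps}\|_\cZ\lesssim\|F\|_\cF .
\end{equation}
Using \eqref{Fbd} for $\gamma\le\delta$ and \eqref{fast} for $\gamma>\delta$, we also have
\begin{equation}\label{allgamma}
\cN\le C_\eps\|F\|\qquad\text{for all }\gamma\ge\gamma_1:=\Gamma_1\eps^2 .
\end{equation}

({\it Causality.}) Now let $V$ solve \eqref{lin}, and continue it beyond $I_\eps$ with $F=0$. Let $A$ be $-\sD\Delta$ followed by the Leray projection, acting on admissible fields. It is self-adjoint and uniformly positive, and $\|AV\|$ is uniformly equivalent to $\|V\|_{H^2}$ by \eqref{stokes}. For $t<0$ put $V(t)=\chi(|t|)e^{-|t|A}V(0)$. This adds a forcing supported in $[-2,0]$, whose $L^2$ and $\cF$ norms are $\lesssim\|V(0)\|_{H^1}$.

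By the energy estimate, $e^{-\gamma t}V$ has finite norm $\cN$ for large $\gamma$. Suppose that this holds for some $\gamma>\gamma_1$, and let $0<\nu\le1/(2C_\eps)$. Apply \eqref{allgamma} to $e^{-\gamma t+\nu\min(t,n)}V$, absorb the term coming from the derivative of the extra weight, and let $n\to\infty$. Since the forcing has compact support in time, $e^{-(\gamma-\nu)t}V$ has finite norm too. After finitely many steps we reach $\gamma_1$.

We may therefore apply \eqref{line} to $e^{-\gamma_1t}V$. On $I_\eps$ the weight lies between $e^{-\Gamma_1T_0}$ and $1$, and the result follows.
\end{proof}

\section{Nonlinear convergence}\label{s:nonlin}

\subsection{Data near the expansion}

The quadratic term is bounded from $\cZ\times\cZ$ to $\cF$ with no loss in $\eps$.

\begin{lemma}\label{l:bilinear}
We have $\|V\|_{L^4(I_\eps\times\Omega_\eps)}\lesssim\|V\|_\cZ$ and $\|B(V,V')\|_\cF\lesssim\|V\|_\cZ\|V'\|_\cZ$.
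\end{lemma}

\begin{proof}
The embedding $H^{1/2}(\TT)\subset L^4(\TT)$ scales to $\|\vp\|_{L^4_x}\lesssim\|\mu^{1/2}\vp\|_{L^2_x}$, also for functions with values in a Hilbert space. This gives Ladyzhenskaya's inequality and a dual form:
\begin{equation}\label{lady}
\|\vp\|_{L^4_{t,x}}^2\lesssim\|\vp\|_{L^\infty_tL^2}\|\mu\vp\|,\qquad|f|_*\lesssim\|f\|_{L^{4/3}_{t,x}} .
\end{equation}
To check the second, let $y(t)=\|f(t)\|_{L^{4/3}_x}$ and normalize $\int y^{4/3}\,dt=1$. By duality, $\|\mu^{-1/2}f(t)\|\lesssim y(t)$. Let $f_1(t)$ be the part of $f(t)$ at frequencies with $\mu\le y(t)^{2/3}$, and let $f_2=f-f_1$. Then $\|f_1(t)\|\lesssim y^{4/3}$ and $\|\mu^{-1}f_2(t)\|^2\lesssim y^{4/3}$, as required.

The first assertion of the lemma follows from \eqref{lady} and $L^\infty_tH^1\cap L^2_tH^1\subset L^4$.

For the second, write $V=q^\flat\vp+\tilde V$ and $V'=q^\flat\vp'+\tilde V'$, with all the norms defining $\cZ$ at most one. Then
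\[
B(V,V')=B_K(q\vp,q\vp')^\flat+\sum\psi g+B(\tilde V,\tilde V') .
\]
In the finite sum, each $\psi$ is a component of $\vp$, $\vp'$ or $\nabla_x\vp'$, and each $g$ satisfies $\|g\|\lesssim1$.

The first term is bounded in $L^2$ by \eqref{lady}. Since $q$ is odd, $B_K(q\vp,q\vp')$ is even. By \eqref{avg}, the odd part of the truncated lift of this term is $O(\eps^\infty)$.

Each $\psi$ is bounded in $L^\infty$ and in $L^4_{t,x}$, so $\|\psi g\|\lesssim1$. Since $\psi$ has spectrum in $|\xi|\le3\delta$, we have $\chi_\delta(\psi g)^\sharp=\chi_\delta(\psi\,\chi_{5\delta}g^\sharp)$. By \eqref{lady} and \eqref{trace},
\[
|\chi_\delta(\psi g)^\sharp|_*\lesssim\|\psi\|_{L^4_{t,x}}\|\chi_{5\delta}g^\sharp\|\lesssim1 .
\]
Finally, $\|B(\tilde V,\tilde V')\|\lesssim\|\tilde V\|_{H^2}\|\tilde V'\|_{H^1}$ at each time. So the last term is bounded in $L^1_tL^2\cap L^2_tL^2$, and \eqref{Fbd} applies.
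\end{proof}

\begin{proposition}\label{p:pert}
Let $U^a=(\cU^\eps)^\flat+U'$ be admissible, lie in $C(I_\eps;H^2)\cap C^1(I_\eps;L^2)$, and solve \eqref{bous} with residual $R^a$. Suppose that for all $V$,
\[
\|B(U'(t),V)+B(V,U'(t))\|\le\beta(t)\|V\|_{H^1},
\]
where $\beta\to0$ in $L^1\cap L^\infty(I_\eps)$ as $\eps\to0$. Let $U(0)$ be admissible. If
\[
d:=\|U(0)-U^a(0)\|_{H^1}+\|R^a\|_{L^1_tL^2\cap L^\infty_tL^2}
\]
is below a threshold independent of $\eps$, then the strong solution exists on $I_\eps$ and $\|U-U^a\|_\cZ\lesssim d$. If $U(0)\in H^2$, then also
\begin{equation}\label{sup}
\|U-U^a\|_{L^\infty}\lesssim d+\|U(0)-U^a(0)\|_{H^2}.
\end{equation}
\end{proposition}

\begin{proof}
The difference $V=U-U^a$ must solve \eqref{lin} with
\[
F=-R^a-B(U',V)-B(V,U')-B(V,V).
\]
By Lemma \ref{l:bilinear} and \eqref{Fbd}, $\|F\|_\cF\lesssim d+o(1)\|V\|_\cZ+\|V\|_\cZ^2$, with the corresponding bound for differences. Proposition \ref{p:cauchy} therefore gives a contraction on a ball of radius $Cd$ in $\cZ$. Its fixed point lies in $L^\infty_tH^1\cap L^2_tH^2$, so $U^a+V$ is the unique strong solution.

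For \eqref{sup}, write the projected equation as $\D_tV+AV=G$. At each time,
\[
\|G\|\lesssim\|R^a\|+\|V\|_{H^1}(1+\|V\|_{L^\infty})\lesssim d\,(1+\|V\|_{L^\infty}).
\]
Agmon's inequality $\|V\|_{L^\infty}^2\lesssim\|V\|_{H^1}\|V\|_{H^2}$ gives $\|e^{-tA}\|_{L^2\to L^\infty}\lesssim t^{-3/4}e^{-ct}$. By Duhamel's formula,
\[
\|V\|_{L^\infty}\lesssim\|V(0)\|_{H^2}+d\,(1+\|V\|_{L^\infty}).
\]
The left side is finite for a strong solution with $H^2$ data, and $d$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Apply Proposition \ref{p:pert} with $U^a=U^{\eps,N}$. By Theorem \ref{t:asym}, both $\beta(t)$ and $\|R^a(t)\|$ are $O(\eps^N)$. The interval has length $T_0/\eps^2$, so $\beta\to0$ in $L^1\cap L^\infty$ and $d\lesssim\eta+\eps^{N-2}$.
\end{proof}

\subsection{Unprepared data}

Let $K=\nabla\Theta(0,X)$. A mismatch in the first corrector relaxes on the fast time scale according to
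\begin{equation}\label{layer}
\D_tY+\cL_KY+\nabla_K\varpi+\nabla_X\hat P=0,\qquad\dv_KY=0,\qquad\dv_X\la Y_h\ra=0,
\end{equation}
where $Y(t,X,\theta,z)$ vanishes at the plates, $\la\varpi\ra=0$, and $\hat P=\hat P(t,X)$.

\begin{lemma}\label{l:layer}
For smooth data satisfying these constraints, \eqref{layer} has a solution $q\vp_\infty+\tilde Y(t)$, with $\vp_\infty(X)$ smooth. The field $\tilde Y$ solves \eqref{layer} with pressures $\tilde\varpi$, $\hat P$. For every $s$, the $H^s(\TT)$ norms of $(\tilde Y,\tilde\varpi)\in\cX$ and of $\D_t\tilde Y\in L^2(\cC)$ are $O(e^{-ct})$ for some $c>0$.
\end{lemma}

\begin{proof}
Taking the mean over $\cC$ determines $\hat P$, and \eqref{layer} becomes
\[
\D_tY=L_0(K)Y+\nabla_X\Delta_X^{-1}\dv_X\la(\cL_KY)_h\ra .
\]
Replace $Y_h$ by $KY_h$ if $m=2$, and by $(k\cdot Y_h,k^\perp\cdot Y_h)$ if $m=1$. This makes the constraint $\dv_KY=0$ independent of $X$. Then $L_0(K(X))$ is a smooth, uniformly sectorial family with a fixed domain, so it is sectorial on functions of class $H^s$ in $X$.

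The mean $\la\cL_KY\ra$ involves only $\|Y\|_{H^1(\cC)}$ and the traces of $\D_zY$ at the plates. Hence the nonlocal term has relative bound zero, and the sum generates an analytic semigroup. The semigroup conserves $\dv_X\la Y_h\ra$, and we restrict it to the subspace where this quantity vanishes.

For $\Re\lambda\ge0$ and $\lambda\ne0$, the resolvent applied to $Y_0$ is the field part of
\[
\sR_\lambda f+\lambda^{-1}\D_\theta\bar Z\,\ell_\lambda f,\qquad f=Y_0-\nabla_X\hat P,\qquad\dv_X(M(K,\lambda)\nabla_X\hat P)=\dv_X\sJ_\lambda Y_0 .
\]
The last equation is uniquely solvable modulo constants, as shown before \eqref{darcy}. So the resolvent is analytic near the closed right half-plane, except for a simple pole at zero. Its residue is $q\vp_\infty$, where $\vp_\infty=\ell_0f$ is smooth. By sectoriality, the rest of the spectrum lies in a half-plane $\Re\lambda<-c$. The data belong to the domain of the generator, so $\tilde Y$ decays exponentially in the graph norm. The equation gives the bound for $\tilde\varpi$.
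\end{proof}

To a solution $\tilde Y$ of \eqref{layer} associate the field on $\Omega_\eps$
\begin{equation}\label{Vl}
V^l=\eps\big(\tilde Y+\eps\nabla_X\times\sA[\tilde Y]\big)\big|_{\theta=\Theta(0,X)/\eps}.
\end{equation}
By Lemma \ref{l:pot}, its velocity is a curl plus $\eps\rho\la\tilde Y_h\ra$. So $V^l$ is admissible.

\begin{proof}[Proof of Corollary \ref{c:data}]
The corrector $U_1(0)$ satisfies \eqref{compat}. We may therefore apply Lemma \ref{l:layer} with data $Y-U_1(0)$. Choose $\vp_0=\vp_\infty$ in Theorem \ref{t:asym}, and put $U^a=U^{\eps,3}+V^l$. At $t=0$, the shift of $\Psi$ by $\eps\vp_\infty$ contributes $\eps q\vp_\infty+O(\eps^2)$. Since $|\Omega_\eps|^{1/2}\sim\eps^{-1}$, it follows that
\[
\|U(0)-U^a(0)\|_{H^2}\lesssim\eta+\eps .
\]
By \eqref{trace}, Sobolev embedding on $\cC$, and the Gagliardo--Nirenberg inequality,
\[
\|V^l\|_{H^2}\lesssim e^{-ct},\qquad\|V^l\|_{L^\infty}\lesssim\eps e^{-ct},\qquad\|\nabla V^l\|_{L^4}\lesssim\eps^{1/2}e^{-ct}.
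\]
Thus $\|B(V^l,V^l)\|\lesssim\eps e^{-ct}$, and in Proposition \ref{p:pert} we may take $\beta\lesssim\eps^3+\eps^{1/2}e^{-ct}$.

Give $V^l$ the pressure $p^l=\eps\tilde\varpi|_{\theta=\Theta(0,X)/\eps}+\hat P$. The coefficients of $\cL^\eps$ differ by $O(\eps(1+t))$ from those of the initial pattern \eqref{mod}. The leading terms of $(\D_t+\cL^\eps)V^l+\nabla p^l$ cancel by \eqref{layer}, and every other term carries this difference or a further factor $\eps$. Hence
\begin{equation}\label{layerres}
\|(\D_t+\cL^\eps)V^l+\nabla p^l\|\lesssim\eps(1+t)e^{-ct}.
\end{equation}
Proposition \ref{p:pert} applies with $d\lesssim\eta+\eps$. Since $U^a$ differs from \eqref{mod} by $O(\eps)$ in $L^\infty$, estimate \eqref{sup} proves the corollary.
\end{proof}

\subsection{The infinite layer}

\begin{proof}[Proof of Corollary \ref{c:infinite}]
We first approximate $V_0$ in $H^1$ by admissible fields of bounded support. The flux $Q=\int_0^1(V_0)_h\,dz$ is divergence free in $H^1(\R^2)$, so it is a limit of compactly supported divergence free fields. This deals with $\rho Q$. The field $V_0-\rho Q$ has zero flux. Multiply it by $\chi(|x|/L)$, and subtract $e_3\int_0^zg\,dz$, where $g$ is the resulting divergence. This gives admissible approximations as $L\to\infty$.

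Choose $\TT$ so that $\Theta=KX$ is a phase, and take $P=0$ and $T_0=1$. Assumption \ref{ass3} holds by \eqref{ell} and Fourier series, and $U^{\eps,N}$ is the exact pattern. Regard the approximations of $V_0$ as data in $\Omega_\eps$, with $\eps\to0$. Proposition \ref{p:pert} and Lemma \ref{l:bilinear} give perturbations on $[0,\eps^{-2}]$ bounded by $C\|V_0\|_{H^1}$ in $L^\infty_tH^1\cap L^4$. On every unit time interval they are also uniformly bounded in $L^2_tH^2$. By the equation, their time derivatives and pressure gradients are uniformly bounded in $L^2$ there.

By local compactness, a subsequence converges to a global strong solution $V$ in the infinite layer with the same bounds. It is uniformly continuous in time with values in $L^2$, and hence in $L^4$. Since $\int_0^\infty\|V\|_{L^4}^4\,dt<\infty$, we have $\|V(t)\|_{L^4}\to0$.
\end{proof}

\appendix
\section{The mean-flow condition}\label{s:mean}

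For $\Re\lambda\ge0$ and $\lambda\neq0$, problem \eqref{cell} gives
\begin{equation}\label{Mres}
M(K,\lambda)g=\big\la\big((\lambda-L_0)^{-1}g\big)_h\big\ra .
\end{equation}
Put $V=(\lambda-L_0)^{-1}g$. For large $|\lambda|$ we have $|\lambda|\|V\|+\|V\|_{H^2}\lesssim|g|$, as in \eqref{crude}. The mean of the equation is $\lambda\la V_h\ra=g-\la(\cL_KV)_h\ra$. By the trace inequality, the last term is $O(\|V\|^{1/4}\|V\|_{H^2}^{3/4})$. Hence, locally uniformly in $K$,
\begin{equation}\label{Minf}
\lambda M(K,\lambda)=\mathrm{Id}+O(|\lambda|^{-1/4}).
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:auto}]
(i) For large $|\lambda|$, \eqref{Minf} shows that \eqref{meanflow} has only constant solutions. For $\lambda$ in a bounded set and $K\equiv K_0$, estimate \eqref{darcy} follows from \eqref{ell} and Fourier series. It persists when $K$ is uniformly close to $K_0$.

(ii) For standard rolls, the velocity component along $k^\perp$ decouples from the other unknowns in \eqref{cell}. So $M$ is diagonal in the frame $(k,k^\perp)$, and by equivariance its eigenvalues depend only on $|k|$ and $\lambda$. Multiplying \eqref{meanflow} by the conjugate of $\hat P$ gives
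\[
\int_\TT\big(m_\parallel|\D_\parallel\hat P|^2+m_\perp|\D_\perp\hat P|^2\big)\,dX=0,
\]
where $\D_\parallel$ and $\D_\perp$ are the unit derivatives along $k$ and $k^\perp$. If the convex hull omits zero, then $\nabla\hat P=0$.

When $J$ is a single point, the convex hull is the set of values $\xi\cdot M\xi$ with $|\xi|=1$. It omits zero by \eqref{ell}. The same then holds for a short interval about that point, by continuity for bounded $\lambda$ and by \eqref{Minf} for large $\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:nec}]
A nonconstant solution $\hat P$ of \eqref{meanflow} is smooth by \eqref{ell}. By \eqref{Mres}, the field $e^{\lambda t}(\lambda-L_0)^{-1}\nabla_X\hat P$ is a smooth nonzero solution of \eqref{layer}. Let $\tilde Y$ be its real or imaginary part, chosen so that $\|\tilde Y(t)\|$ is unbounded, and define $V^l$ by \eqref{Vl}.

Suppose that the conclusion of Theorem \ref{t:main} holds. Take $U(0)=U^{\eps,N}(0)+\alpha V^l(0)$, with $\alpha>0$ small and fixed. Then $\eta\lesssim\alpha$. On any fixed time interval, $U^{\eps,N}+\alpha V^l$ has bounded gradient, and its residual is $O(\eps)$ in $L^2$ by the calculation leading to \eqref{layerres}. The $L^2$ energy estimate therefore gives, for each fixed $t$,
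\[
\|U(t)-U^{\eps,N}(t)-\alpha V^l(t)\|\to0\qquad\text{as }\eps\to0 .
\]
By nonstationary phase, $\|V^l(t)\|\to\|\tilde Y(t)\|_{L^2(\TT\times\cC)}$. So \eqref{mainbd} bounds $\|\tilde Y(t)\|$ independently of $t$, which is a contradiction.
\end{proof}

\end{document}
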